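\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath}
\newcommand{\ls}{\leqslant}
\newcommand{\gr}{\geqslant}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[A dimension-free Cram\'er theorem]{A dimension-free Cram\'er theorem for log-concave measures, nonlinear large deviations and random polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a non-asymptotic large deviation principle, with the exact rate function, for every log-concave probability measure, every norm and every Borel set. The Cram\'er transform determines the logarithm of the measure up to a factor $1\pm\e$, once the set is enlarged by $28/\e$ times the mean deviation in that norm. The order $1/\e$ is optimal in both directions. We deduce a mean-field formula with optimal error for arbitrary log-concave reference measures, and a dimension-free shape theorem for random samples and their convex hulls.
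\end{abstract}

\maketitle

\section{Introduction}

This paper asks how much of a log-concave distribution is determined by its Cram\'er transform. Let $X$ be a random vector in $\R^n$ with law $\mu$, and put
\[
\Lambda_\mu(\xi)=\log\E e^{\langle X,\xi\rangle},\qquad
\Lambda^\ast_\mu(x)=\sup_{\xi\in\R^n}\big(\langle x,\xi\rangle-\Lambda_\mu(\xi)\big).
\]
Tukey's depth $q_\mu(x)$ is the infimum of the measures of the closed half-spaces that contain $x$. Chernoff's bound gives $q_\mu\ls e^{-\Lambda_\mu^\ast}$. Brazitikos, Giannopoulos and Pafis \cite{BGP} reversed this bound for uniform measures on convex bodies, with a loss $e^{O(\sqrt n)}$. Brazitikos and Chasapis \cite{BC} then proved that, for every log-concave $\mu$ and every $\e\in(0,1)$,
\begin{equation}\label{eq:BC}
\Lambda^\ast_\mu(x)\gr(1-\e)\log\frac1{q_\mu(x)}+\log\frac{\e}{2^{1-\e}}.
\end{equation}
Thus $\Lambda_\mu^\ast$ gives the correct exponent for half-spaces, with no dependence on the dimension.

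Cram\'er's theorem \cite{DZ} says that $\Lambda^\ast_\mu$ gives the correct exponent for general sets, but only in the limit of many independent summands in a fixed space. Neither half of its proof is dimension-free. The upper bound covers the set by half-spaces, whose number may be exponential in $n$. The lower bound needs an exponential tilt of $\mu$ to be concentrated, and a tilt can be far more spread out than $\mu$. We show that for log-concave measures no limit is needed and the dimension plays no role.

Throughout, a \emph{symmetric convex set} is a closed convex set $K=-K$ with non-empty interior, not necessarily bounded. We write
\[
Q_\mu(K)=\sup_{y\in\R^n}\mu(y+K).
\]

\begin{theorem}\label{thm:main}
Let $\mu$ be a log-concave probability measure on $\R^n$ and let $K$ be a symmetric convex set. Let $\e\in(0,1)$ and $r=14/\e$. Then every Borel set $A$ satisfies
\begin{equation}\label{eq:upper}
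\mu(A)\ls Q_\mu(K)^{\e-1}\exp\Big(-(1-\e)\inf_{A+rK}\Lambda_\mu^\ast\Big),
\end{equation}
and every $x\in\R^n$ satisfies
\begin{equation}\label{eq:lower}
\mu(x+rK)\gr Q_\mu(K)\exp\Big(-\frac{\Lambda^\ast_\mu(x)}{1-\e}\Big).
\end{equation}
\end{theorem}

For example, fix any norm, put $M=\E\|X-\E X\|$, and let $K$ be the ball of radius $2M$. Then $Q_\mu(K)\gr1/2$ by Markov's inequality. So \eqref{eq:upper} and \eqref{eq:lower} are the two halves of a large deviation principle, valid for the single measure $\mu$ at resolution $28M/\e$. No symmetry, independence or smoothness is assumed.

The key is a bound on negative moments. It takes the place of the one-dimensional bound on $\E\,q_\mu(X)^{\e-1}$ from which \eqref{eq:BC} is derived in \cite{BC}.

\begin{theorem}\label{thm:moment}
Under the assumptions of Theorem \ref{thm:main},
\[
\E\big[\mu(X+rK)^{\e-1}\big]\ls Q_\mu(K)^{\e-1}.
\]
\end{theorem}

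Because the rate in Theorem \ref{thm:main} is exact, it yields a variational formula for the free energy of nonlinear functions.

\begin{theorem}\label{thm:meanfield}
Let $X$ have a log-concave law $\mu$ on $\R^n$. Let $F:\R^n\to\R$ be $1$-Lipschitz with respect to a seminorm $\|\cdot\|$, and put $w=\E\|X-\E X\|$ and $\Phi(a)=\sup_x\big(F(x)-a\Lambda_\mu^\ast(x)\big)$. For every $\e\in(0,1)$,
\begin{equation}\label{eq:mf}
\Phi\Big(\frac1{1-\e}\Big)-\frac{28w}{\e}-\log2\ \ls\ \log\E e^{F(X)}\ \ls\ \Phi(1-\e)+\frac{28w}{\e}+\log 2.
\end{equation}
If moreover $0\ls F\ls L$, then
\begin{equation}\label{eq:mf2}
\Big|\log\E e^{F(X)}-\sup_x\big(F(x)-\Lambda^\ast_\mu(x)\big)\Big|\ls15\sqrt{wL}+\log2.
\end{equation}
\end{theorem}

For a smooth Lipschitz function one may take $\|x\|=\sup_y|\langle\nabla F(y),x\rangle|$. Then $w$ is the mean width of the set of gradients of $F$, measured by $\mu$ itself.

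The second application concerns the random polytope $K_N=\conv\{X_1,\dots,X_N\}$, where the $X_i$ are independent with law $\mu$.

\begin{theorem}\label{thm:shape}
Let $\mu$ be a centered log-concave probability measure on $\R^n$. Let $\|\cdot\|$ be a norm with unit ball $U$, and put $M=\E\|X\|$. Let $N\gr2$, $B=\{\Lambda^\ast_\mu\ls\log N\}$ and $\e\in(0,1/2]$. With probability at least $1-2N^{-\e}-2N\exp(-N^\e/2)$,
\[
(1-\e)^2B\subseteq\{X_1,\dots,X_N\}+\frac{84M}{\e}U
\qquad\text{and}\qquad
K_N\subseteq\frac{1+\e}{1-\e}B+\frac{28M}{\e}U .
\]
\end{theorem}

Put $R=\max_{x\in B}\|x\|$. On this event both the sample and its convex hull lie within Hausdorff distance $4\e R+84M/\e$ of $B$. So if $N\to\infty$ and $M=o(R)$, they have the same asymptotic shape as $B$, however the dimension varies.

Proposition \ref{prop:sharp} shows that the order $1/\e$ is optimal in each of \eqref{eq:upper} and \eqref{eq:lower}, and that the error $\sqrt{wL}$ is optimal in \eqref{eq:mf2}. Our results do not settle two problems that concern finer scales than the mean deviation: the threshold conjecture for $\E\mu(K_N)$ in \cite{BC}, and the infimum convolution conjecture of \cite{LW}.

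Section \ref{sec:prelim} collects the tools and discusses earlier work. Theorem \ref{thm:moment} is proved in Section \ref{sec:moments}. Section \ref{sec:ldp} contains the large deviation results and their optimality, and Section \ref{sec:polytopes} treats random polytopes.

\section{Preliminaries and Background}\label{sec:prelim}

\subsection{Log-concave probability measures}

All log-concave probability measures below have a log-concave density $f$ on $\R^n$. Such a measure has a closed convex support and finite moments of all orders. We use three classical facts; see \cite{BGVV} for background.

\begin{itemize}
\item[(P)] (Pr\'ekopa \cite{Pre}) Convolutions of log-concave functions are log-concave. In particular, if $h$ is integrable and log-concave and $K$ is convex, then $c\mapsto\int_{c+K}h$ is log-concave.
\item[(A)] (Anderson \cite{And}) If in addition $h$ is even and $K=-K$, then $\int_{c+K}h\ls\int_Kh$ for all $c$. This follows from (P), since an even log-concave function is largest at $0$.
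\item[(G)] (Gr\"unbaum) A closed half-space containing the barycenter of a log-concave probability measure has measure at least $1/e$.
\end{itemize}

\subsection{The Cram\'er transform and half-space depth}

The function $\Lambda^\ast_\mu$ is convex and non-negative. It vanishes at $\E X$, and it is infinite outside the support of $\mu$. The first lemma is the standard Chernoff bound for convex sets.

\begin{lemma}\label{lem:chernoff}
Let $D$ be a closed convex set with $\mu(D)>0$, and let $b\in D$ be the barycenter of $\mu(\,\cdot\mid D)$. Then $\Lambda^\ast_\mu(b)\ls-\log\mu(D)$ and $q_\mu(b)\gr\mu(D)/e$.
\end{lemma}

\begin{proof}
By Jensen's inequality, $\Lambda_\mu(\xi)\gr\log\int_De^{\langle x,\xi\rangle}d\mu(x)\gr\log\mu(D)+\langle b,\xi\rangle$ for every $\xi$. This is the first claim. The second is (G) for the log-concave measure $\mu(\,\cdot\mid D)$.
\end{proof}

The second lemma is the tangent argument used in \cite{BC} to prove \eqref{eq:BC}.

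\begin{lemma}\label{lem:tangent}
Let $g:\R^n\to(-\infty,\infty]$ be convex and finite on a neighbourhood of the support of $\mu$. If $\E e^{g(X)}\ls1$, then $g\ls\Lambda^\ast_\mu$ everywhere.
\end{lemma}

\begin{proof}
It suffices to consider $x$ in the support. Let $\xi$ be a subgradient of $g$ at $x$. Then
\[
1\gr\E e^{g(X)}\gr\E e^{g(x)+\langle X-x,\xi\rangle}=e^{g(x)-\langle x,\xi\rangle+\Lambda_\mu(\xi)}\gr e^{g(x)-\Lambda^\ast_\mu(x)}.\qedhere
\]
\end{proof}

\subsection{Earlier work}

For the standard Gaussian measure, \eqref{eq:lower} holds with $\e=0$ and $r=1$, by the Cameron--Martin formula and Jensen's inequality.

For general log-concave measures, the closest work concerns estimates up to unspecified constants. Paouris \cite{Pao} compared weak and strong moments of the Euclidean norm. Lata{\l}a and Wojtaszczyk \cite{LW} raised the question for arbitrary norms, and Zhang \cite{Zha} recently proved Lata{\l}a's conjecture on this comparison. These results concern complements of balls. Mendelson, Milman and Paouris \cite{MMP} formulated a dual Sudakov packing estimate for centroid bodies. Estimates of these two kinds can also be read off from Proposition \ref{prop:half}, which for us is only an intermediate step. Our subject is the exact rate for arbitrary sets. For recent work on $\Lambda^\ast_\mu$ and depth in the threshold problem, see \cite{GT,Paf}.

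Mean-field formulas such as \eqref{eq:mf2} go back to Chatterjee and Dembo \cite{CD}. Eldan \cite{Eld} bounded the error on the discrete cube in terms of the Gaussian width of the set of gradients. Augeri \cite{Aug} proved a bound linear in the Bernoulli width, together with related transport inequalities for the exponential measure. These results rely on a product structure, which Theorem \ref{thm:meanfield} does not need.

The use of level sets of $\Lambda_\mu^\ast$ to describe $K_N$ originates with Dyer, F\"uredi and McDiarmid \cite{DFM}. Dafnis, Giannopoulos and Tsolomitis \cite{DGT} compared $K_N$ with centroid bodies up to constants. Fresen \cite{Fre} proved an asymptotically exact shape theorem in fixed dimension.

\section{Negative moments of the measure of a random ball}\label{sec:moments}

Let $X,X'$ be independent with law $\mu$, and put
\[
S=\frac{X+X'}2,\qquad W=\frac{X-X'}2 .
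\]
These are the variables used by Schechtman, Schlumprecht and Zinn \cite{SSZ} for the Gaussian correlation problem. For general $\mu$ they are not independent. All we need is that, given $S$, the law of $W$ is even and log-concave. We use the conventions $1/0=\infty$ and $0\cdot\infty=0$.

\begin{lemma}\label{lem:sym}
For every Borel function $g:\R^n\to[0,\infty]$,
\[
\E\big[g(S)\mathbf 1_K(X')\big]\ls\E\big[g(S)\mathbf 1_K(W)\big].
\]
\end{lemma}

\begin{proof}
The pair $(S,W)$ has density $2^nh_s(w)$, where $h_s(w)=f(s+w)f(s-w)$. For each $s$, the function $h_s$ is even, log-concave and integrable. Since $X'=S-W$ and $K=-K$, we have $X'\in K$ exactly when $W\in S+K$. By (A), $\int_{s+K}h_s\ls\int_Kh_s$. Multiply by $2^ng(s)$ and integrate over $s$.
\end{proof}

This gives a bound with the full exponent $-1$, but at the point $X/2$ in place of $X$.

\begin{proposition}\label{prop:half}
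Put $m(x)=\mu(x+\frac72K)$, and assume that $\mu(K)>0$. Then, for every real $k\gr1$,
\[
\E\Big[m\Big(\frac X{2k}\Big)^{-k}\Big]\ls\mu(K)^{-k}.
\]
\end{proposition}

\begin{proof}
We first treat $k=1$, by applying Lemma \ref{lem:sym} to $g(s)=1/\mu(s+3K)$.

If $W\in K$, then $X'\in X+2K$ and $X+2K\subseteq S+3K$. Also $\mu(X+2K)>0$ almost surely. Integrating first over $X'$, we get
\[
\E\big[g(S)\mathbf 1_K(W)\big]\ls\E\,\frac{\mathbf 1_{X+2K}(X')}{\mu(X+2K)}=1 .
\]
If $X'\in K$, then $S+3K\subseteq\frac12X+\frac72K$. By independence,
\[
\E\big[g(S)\mathbf 1_K(X')\big]\gr\mu(K)\,\E\big[m(X/2)^{-1}\big].
\]
Lemma \ref{lem:sym} now gives $\E[m(X/2)^{-1}]\ls\mu(K)^{-1}$.

For general $k$, note that $m$ is log-concave by (P), and that $m(0)\gr\mu(K)$. Hence
\[
m\Big(\frac x{2k}\Big)^k\gr m\Big(\frac x2\Big)\,m(0)^{k-1}\gr m\Big(\frac x2\Big)\,\mu(K)^{k-1}.
\]
The claim follows from the case $k=1$.
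\end{proof}

Proposition \ref{prop:half} says that $\mu$ gives substantial mass to balls around the contracted point $X/(2k)$. To return to $X$, we replace $\mu$ by the law of the contracted point. The next lemma allows this. It is an averaged form of the usual comparison between packings and coverings, and it does not use log-concavity.

\begin{lemma}\label{lem:ratio}
Let $\alpha,\beta$ be Borel probability measures on $\R^n$, let $Y$ have law $\alpha$, and let $D$ be a symmetric convex set. Then
\[
\E\,\frac{\beta(Y+D)}{\alpha(Y+2D)}\ls1 .
\]
\end{lemma}

\begin{proof}
The denominator is almost surely positive. Since $D=-D$, Tonelli's theorem shows that the left-hand side equals
\[
\int\E\,\frac{\mathbf 1_{z+D}(Y)}{\alpha(Y+2D)}\,d\beta(z).
\]
If $Y\in z+D$, then $Y+2D\supseteq z+D$. So the inner expectation is at most $1$ for every $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moment}]
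The left-hand side does not change when $\mu$ is translated. It therefore suffices to prove the bound with $\mu(K)$ in place of $Q_\mu(K)$, assuming that $\mu(K)>0$.

Suppose first that $\e\ls1/2$, and put $k=(1-\e)/\e\gr1$. Let $\alpha$ be the law of $Y=X/(2k)$, and set
\[
Z=\alpha(Y+7K)=\mu(X+14kK).
\]
Lemma \ref{lem:ratio}, with $\beta=\mu$ and $D=\frac72K$, gives $\E[m(Y)/Z]\ls1$. By H\"older's inequality and Proposition \ref{prop:half},
\begin{align*}
\E Z^{\e-1}
&=\E\Big[\Big(\frac{m(Y)}Z\Big)^{1-\e}m(Y)^{-(1-\e)}\Big]\\
&\ls\Big(\E\frac{m(Y)}{Z}\Big)^{1-\e}\big(\E\, m(Y)^{-k}\big)^{\e}
\ls\mu(K)^{-k\e}=\mu(K)^{\e-1}.
\end{align*}
Since $14k\ls r$, we have $\mu(X+rK)\gr Z$, and the claim follows.

The case $k=1$ of this computation reads $\E[\mu(X+14K)^{-1/2}]\ls\mu(K)^{-1/2}$. For $\e>1/2$, combine it with $r\gr14$ and with Jensen's inequality for the power $2(1-\e)<1$.
\end{proof}

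\section{Sharp large deviation estimates}\label{sec:ldp}

\subsection{Proof of Theorem \ref{thm:main}}

Write $Q=Q_\mu(K)$ and $u(x)=\mu(x+rK)$. For a Borel set $A$, Theorem \ref{thm:moment} gives
\begin{equation}\label{eq:sup}
\mu(A)\ls\sup_{A}u^{1-\e}\cdot\E\big[u(X)^{\e-1}\big]\ls Q^{\e-1}\sup_Au^{1-\e}.
\end{equation}
By Lemma \ref{lem:chernoff}, $u(x)\ls\exp(-\inf_{x+rK}\Lambda_\mu^\ast)$. This proves \eqref{eq:upper}.

Next, consider $g=(1-\e)\log(Q/u)$. It is convex by (P). It is finite near the support of $\mu$, because $0$ is an interior point of $K$. Theorem \ref{thm:moment} says that $\E e^{g(X)}\ls1$. By Lemma \ref{lem:tangent}, $g\ls\Lambda^\ast_\mu$, which is \eqref{eq:lower}.\qed

\medskip
The half-space depth can serve as the rate function equally well.

\begin{corollary}
Under the assumptions of Theorem \ref{thm:main},
\[
\mu(A)\ls\Big(\frac{e}{Q_\mu(K)}\sup_{A+rK}q_\mu\Big)^{1-\e}
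\qquad\text{and}\qquad
\mu(x+rK)\gr Q_\mu(K)\,q_\mu(x)^{1/(1-\e)} .
\]
\end{corollary}

\begin{proof}
For the first bound, insert the second claim of Lemma \ref{lem:chernoff} into \eqref{eq:sup}. The second bound follows from \eqref{eq:lower} and $q_\mu\ls e^{-\Lambda^\ast_\mu}$.
\end{proof}

We also obtain Cram\'er's theorem itself at every finite sample size.

\begin{corollary}
Let $\bar X_N$ be the average of $N$ independent copies of a log-concave random vector $X$ with law $\mu$. Fix a norm with unit ball $U$ and $\e\in(0,1)$, and put $\delta=\frac{28}{\e}\E\|\bar X_N-\E X\|$. For every Borel set $A$ and every $x$,
\[
\P(\bar X_N\in A)\ls2\exp\Big(-(1-\e)N\inf_{A+\delta U}\Lambda^\ast_\mu\Big),
\]
\[
\P(\|\bar X_N-x\|\ls\delta)\gr\frac12\exp\Big(-\frac{N\Lambda^\ast_\mu(x)}{1-\e}\Big).
\]
\end{corollary}

\begin{proof}
The law of $\bar X_N$ is log-concave by (P), and its Cram\'er transform is $N\Lambda^\ast_\mu$. Apply Theorem \ref{thm:main} with $K=2\,\E\|\bar X_N-\E X\|\,U$.
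\end{proof}

For sequences in growing dimension, the large deviations of every Lipschitz statistic reduce to a deterministic variational problem. In contrast with the G\"artner--Ellis theorem, neither differentiability of a limit nor exponential tightness is required.

\begin{corollary}
For each $j$, let $\mu_j$ be a log-concave probability measure on a finite-dimensional normed space with unit ball $U_j$. Let $T_j$ be a $1$-Lipschitz map from this space to a fixed metric space $\mathcal Y$. Suppose that $s_j\to\infty$ and that $\log Q_{\mu_j}(\delta U_j)=o(s_j)$ for every $\delta>0$. Let $D\subseteq\mathcal Y$, let $D_\delta$ be its open $\delta$-neighbourhood, and put
\[
a_j(\delta)=-\frac1{s_j}\log\mu_j\big(T_j^{-1}D_\delta\big),\qquad
b_j(\delta)=\frac1{s_j}\inf_{T_j^{-1}D_\delta}\Lambda^\ast_{\mu_j}.
\]
Then $\lim_{\delta\to0}\liminf_ja_j(\delta)=\lim_{\delta\to0}\liminf_jb_j(\delta)$. The same holds with $\limsup$ in place of $\liminf$.
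\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} with $K=\frac{\e\delta}{14}U_j$. Since $T_j^{-1}D_\delta+\delta U_j\subseteq T_j^{-1}D_{2\delta}$, we get
\[
a_j(\delta)\gr(1-\e)b_j(2\delta)-o(1),\qquad a_j(2\delta)\ls\frac{b_j(\delta)}{1-\e}+o(1).
\]
Let $j\to\infty$, then $\e\to0$, and then $\delta\to0$.
\end{proof}

\subsection{The mean-field formula: Proof of Theorem \ref{thm:meanfield}}

If $w=0$, the seminorm vanishes and $F$ is constant, so we may assume that $w>0$. Put $K=\{\|x\|\ls2w\}$, $r=14/\e$ and $u(x)=\mu(x+rK)$. Then $Q_\mu(K)\gr1/2$, and $F$ differs from $F(x)$ by at most $28w/\e$ on $x+rK$.

For every $x$, \eqref{eq:lower} gives
\[
\E e^{F(X)}\gr e^{F(x)-28w/\e}u(x)\gr\frac12\exp\Big(F(x)-\frac{\Lambda^\ast_\mu(x)}{1-\e}-\frac{28w}{\e}\Big).
\]
This is the left inequality in \eqref{eq:mf}.

Now suppose that $u(x)>0$. Lemma \ref{lem:chernoff} provides $b\in x+rK$ with $\Lambda_\mu^\ast(b)\ls-\log u(x)$. Hence
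\[
F(x)\ls F(b)+\frac{28w}\e\ls\Phi(1-\e)+\frac{28w}{\e}-(1-\e)\log u(x).
\]
Exponentiate, integrate, and apply Theorem \ref{thm:moment}. This gives the right inequality in \eqref{eq:mf}.

Finally, assume that $0\ls F\ls L$. Both $\log\E e^{F(X)}$ and $\Phi(1)$ lie in $[0,L]$. If $L\ls56w$, then \eqref{eq:mf2} holds because $L\ls\sqrt{56wL}$.

Otherwise put $\e=\sqrt{14w/L}<1/2$. We have $\Phi(1-\e)\ls(1-\e)\Phi(1)+\e L\ls\Phi(1)+\e L$. The supremum defining $\Phi(1)$ may be restricted to points with $\Lambda_\mu^\ast\ls L$. Therefore $\Phi(\frac1{1-\e})\gr\Phi(1)-2\e L$. By \eqref{eq:mf}, the error is at most
\[
2\e L+\frac{28w}\e+\log2=4\sqrt{14wL}+\log2\ls15\sqrt{wL}+\log2 .\eqno\qed
\]

\subsection{Optimality}

One example shows that all the error terms have the right order. Let $\mu$ be the product of $n$ standard exponential distributions, let $\mathbf 1=(1,\dots,1)$, and put
\[
K=\Big\{y\in\R^n:\ \sum_i|y_i|\ls n,\ \Big|\sum_iy_i\Big|\ls n^{3/4}\Big\}.
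\]
Here $\Lambda^\ast_\mu(x)=\sum_i(x_i-1-\log x_i)$ on $(0,\infty)^n$, and $\Lambda^\ast_\mu=\infty$ elsewhere. A standard exponential variable has mean absolute deviation $2/e<1$. So $\mu(\mathbf 1+K)\to1$ as $n\to\infty$.

\begin{proposition}\label{prop:sharp}
For this $\mu$ and $K$, the following hold when $n$ is large enough.
\begin{itemize}
\item[(a)] For fixed $\e\in(0,1)$ and $r<1/(2e\e)$, inequality \eqref{eq:lower} fails at some point.
\item[(b)] For fixed $\e\ls1/80$ and $r\ls1/(320\e)$, inequality \eqref{eq:upper} fails for some set.
\item[(c)] For fixed $T\gr1$, there is a function $F$ as in Theorem \ref{thm:meanfield}, with $L=2nT$ and $w\ls n/T$, for which the left-hand side of \eqref{eq:mf2} is at least $0.3n\gr\frac15\sqrt{wL}$.
\end{itemize}
\end{proposition}

Since $w/L$ is arbitrarily small in (c), an error bound linear in $w$ is impossible for general log-concave measures.

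\begin{proof}
Put $I(T)=T-1-\log T$, so that $\Lambda^\ast_\mu(T\mathbf 1)=nI(T)$.

(a) Take $T=1/\e$ and $x=T\mathbf 1$. On $x+rK$ the density of $\mu$ is at most $e^{-nT+o(n)}$. The volume of $rK$ is at most $(2rn)^n/n!\ls(2er)^n$. Thus
\[
\mu(x+rK)\ls e^{-nT+o(n)}(2er)^n .
\]
On the other hand, $I(T)/(1-\e)\ls T-\log T$. So the right-hand side of \eqref{eq:lower} is at least $e^{-nT+o(n)}T^n$. As $2er<T$, the inequality fails for large $n$.

(b) Take $T=1/(80\e)\gr1$, so that $r\ls T/4$. Put
\[
A=\Big\{x\in(0,\infty)^n:\ \Big|\sum_ix_i-nT\Big|\ls n^{3/4},\ \sum_i|x_i-T|\gr\frac{nT}2\Big\}.
\]
Let $\nu$ be the product of exponential distributions with mean $T$. Since $2/e>1/2$, we have $\nu(A)\to1$. On $A$ we have $d\mu/d\nu=e^{-nI(T)+o(n)}$. Hence $\mu(A)=e^{-nI(T)+o(n)}$.

Let $z\in A+rK$ have positive coordinates, and put $v_i=z_i/T$. Then $\sum_i(v_i-1)=o(n)$ and $\sum_i|v_i-1|\gr n/4$. The function $\psi(s)=s-\log(1+s)$ is convex and increasing on $[0,\infty)$, and $v-1-\log v\gr\psi(|v-1|)$ for $v>0$. By Jensen's inequality,
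\[
\Lambda^\ast_\mu(z)=nI(T)+\sum_i(v_i-1-\log v_i)+o(n)\gr n\big(I(T)+\psi(1/4)\big)+o(n),
\]
uniformly in $z$. We have $\psi(1/4)>1/40$ and $\e I(T)\ls\e T=1/80$. It follows that $(1-\e)\big(I(T)+\psi(1/4)\big)>I(T)$. So \eqref{eq:upper} fails for large $n$.

(c) Let $\|\cdot\|_K$ be the gauge of $K$. Put $\|y\|=\frac nT\|y\|_K$, $L=2nT$ and
\[
F(x)=\max\{0,\ L-\|x-T\mathbf 1\|\}.
\]
Then $w\ls\frac nT(2/e+n^{-1/4})\ls n/T$ for large $n$. Evaluating at $T\mathbf 1$ gives
\[
\sup(F-\Lambda^\ast_\mu)\gr L-nT+n\log(eT).
\]
Where $F>0$, we have $\sum_ix_i=nT+o(n)$. Also $\|y\|\gr\frac1T\sum_i|y_i|$. Therefore
\[
\E e^{F(X)}\ls1+e^{L-nT+o(n)}\int_{\R^n}e^{-\sum_i|y_i|/T}\,dy=1+e^{L-nT+o(n)}(2T)^n .
\]
The two quantities in \eqref{eq:mf2} thus differ by at least $n\log(e/2)-o(n)\gr0.3n$, while $\sqrt{wL}\ls\sqrt2\,n$.
\end{proof}

\section{The shape of random polytopes}\label{sec:polytopes}

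\begin{proof}[Proof of Theorem \ref{thm:shape}]
Put $K=2MU$ and $r=14/\e$. Then $Q_\mu(K)\gr1/2$ and $rK=\frac{28M}\e U$. Write $B_t=\{\Lambda^\ast_\mu\ls t\}$. Since $\Lambda_\mu^\ast$ is convex and vanishes at $0$, we have $B_{\lambda t}\subseteq\lambda B_t$ for $\lambda\gr1$, and $\lambda B_t\subseteq B_{\lambda t}$ for $0<\lambda\ls1$.

For the outer inclusion, put $s=\frac{1+\e}{1-\e}\log N$, and let $A$ be the complement of $B_s+rK$. Then $\Lambda^\ast_\mu>s$ on $A+rK$. By \eqref{eq:upper}, $\mu(A)\ls2N^{-1-\e}$. With probability at least $1-2N^{-\e}$, all the points $X_i$ therefore lie in the convex set
\[
B_s+rK\subseteq\frac{1+\e}{1-\e}B+rK,
\]
and then so does $K_N$.

For the inner inclusion, let $x\in(1-\e)^2B$. Then $\Lambda^\ast_\mu(x)\ls(1-\e)^2\log N$, and \eqref{eq:lower} gives
\begin{equation}\label{eq:mass}
\mu(x+rK)\gr\tfrac12N^{\e-1}.
\end{equation}
Choose a maximal family of points $x_j\in(1-\e)^2B$ for which the sets $x_j+rK$ are pairwise disjoint. By \eqref{eq:mass} it has at most $2N^{1-\e}$ members. By maximality, the sets $x_j+2rK$ cover $(1-\e)^2B$.

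Again by \eqref{eq:mass}, a given set $x_j+rK$ contains no sample point with probability at most $\exp(-N^\e/2)$. So, with probability at least $1-2N\exp(-N^\e/2)$, each of these sets contains a sample point. On this event $(1-\e)^2B\subseteq\{X_1,\dots,X_N\}+3rK$.
\end{proof}

\begin{remark}
Let $t>0$. If $\log N\ls\Lambda^\ast_\mu(x)-t$, then $\P(x\in K_N)\ls Nq_\mu(x)\ls e^{-t}$; this is the basic estimate of \cite{DFM}. Inequality \eqref{eq:lower} gives a converse of a stronger kind. If $\log N\gr\Lambda_\mu^\ast(x)/(1-\e)+t$, then with probability at least $1-\exp(-e^t/2)$ one of the points $X_i$ itself lies within distance $28M/\e$ of $x$. This does not require $N>n$.
\end{remark}

\end{document}
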